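\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\br}{\bar\rho}
\newcommand{\vpi}{\varpi}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gder}{G^{\mathrm{der}}}
\DeclareMathOperator{\Hom}{Hom}
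\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title{Lifting Galois representations over global fields: the exact obstruction at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a global field, $p$ any prime other than its characteristic, $G$ any reductive group, and $\cO$ the ring of integers of a $p$-adic field. Suppose we are given a $G$-valued Galois representation modulo $\vpi^n$ and local lifts of it, odd and regular when $F$ is a number field. We prove that they can be approximated by a geometric global lift over the same ring $\cO$ if and only if they satisfy a Brauer--Manin condition. The lift can be taken to have open image in the derived group. Nothing is assumed about the residual image, and $p=2$ and the other bad primes are allowed. This replaces the hypotheses of the lifting theorem of Fakhruddin, Khare and Patrikis by a necessary and sufficient condition. It follows, for example, that over a function field every finitely ramified $p$-adic representation is congruent to a cuspidal one modulo any power of $p$.
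\end{abstract}

\maketitle

\section{Introduction}

In \cite{W}, Wiles asked for an analogue of Serre's conjecture in the reducible case. Does an odd reducible $\br\colon\Gamma_\Q\to\GL_2(k)$ itself, and not just its semisimplification, come from a lattice in the representation attached to a newform? Hamblen and Ramakrishna \cite{HR} made this a lifting problem: one finds an irreducible geometric lift and applies a modularity theorem to it. Fakhruddin, Khare and Patrikis extended the lifting step to reductive groups $G$ and global fields $F$. Write $\fg$ for the Lie algebra of the derived group and $*$ for the Tate dual.

\begin{thmalph}[{\cite[Theorem 5.2]{FKP2}}]\label{A}
Let $p\gg_G0$ and let $\br\colon\Gamma_F\to G(k)$ have local lifts with a common global multiplier. In the number field case let $F$ be totally real, $\br$ odd, and the lifts above $p$ de Rham and Hodge--Tate regular. Assume that
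\begin{itemize}
\item $H^0(\Gamma_F,\br(\fg))=H^0(\Gamma_F,\br(\fg)^*)=H^1(\Gal(F(\br,\mu_p)/F),\br(\fg)^*)=0$;
\item no nonzero $\Fp[\Gamma_F]$-quotient of $\br(\fg)$ is a subquotient of $\br(\fg)^*$.
\end{itemize}
Then, after a finite extension of coefficients, $\br$ has geometric lifts with open image in $\Gder$ that approximate finitely many local lifts as closely as one wishes, on prescribed components.
\end{thmalph}

These hypotheses exclude $p=2$, the trivial representation, and every field containing $\mu_p$. If the coefficient ring is fixed, some condition is needed, since Scavia \cite{Sc} has found mod $p$ representations of $\Gamma_\Q$ with no lift modulo $p^2$. Our main result, Theorem \ref{C}, gives the exact condition. It holds for every prime, every residual image, every coefficient ring, and modulo every power of the uniformizer.

\subsection{Automorphy of reducible Galois representations}

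Let $E/\Q_p$ be finite, with integers $\cO$, uniformizer $\vpi$ and residue field $k$.

\begin{thmalph}[See \S\ref{s:aut}]\label{B}
\begin{enumerate}
\item Let $F$ be a global function field of characteristic different from $p$. Every finitely ramified $\rho_0\colon\Gamma_F\to\GL_d(\cO)$ is congruent, modulo any given power of $\vpi$, to an $\cO$-valued representation attached to a cuspidal automorphic representation. Every $\br\colon\Gamma_F\to\GL_d(k)$ is automorphic.
\item For $p\geq3$, every odd reducible $\br\colon\Gamma_\Q\to\GL_2(k)$ arises from a newform.
\end{enumerate}
\end{thmalph}

The last sentence of (1) also uses Luo's theorem \cite{Luo}. Part (2) removes the excluded character from \cite[Theorem B]{FKP2}.

\subsection{Lifting Galois representations}\label{s:setup}

Let $F$ be a global field of characteristic different from $p$, and put $\Gamma=\Gamma_F$. Let $G$ be a smooth affine $\cO$-group scheme with $G^0$ split reductive and $G/G^0$ finite \'etale. Let $\tilde G$ be the simply connected cover of the derived group $\Gder$ of $G^0$. Let $\fg$ be its Lie algebra and $\Phi^+$ a set of positive roots. Let $N_i$ be the image in $G(\cO)$ of $\ker(\tilde G(\cO)\to\tilde G(\cO/\vpi^i))$. Fix $n\geq1$, put $N=N_n$, and fix a continuous, finitely ramified homomorphism
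\[
\br\colon\Gamma\to G(\cO)/N .
\]
If $p\nmid|\pi_1(\Gder)|$, as for $\GL_d$ and $\mathrm{GSp}_{2d}$ at all $p$, this is the same as a representation modulo $\vpi^n$ together with a lift of its multiplier. In general it is a refinement of those data, and every lift of them determines such a refinement.

Lifts of $\br$ to $G(\cO)$ are sections of $\Pi=G(\cO)\times_{G(\cO)/N}\Gamma$, an extension of $\Gamma$ by $N$. An \emph{adelic lift} is a family $(\rho_v)$ of local lifts at all places, almost all unramified. A class $b\in H^2(\Pi,\mu_{p^\infty})$ is \emph{unramified} if, for almost all $v$, it pulls back to zero under every local lift at $v$.

At a real place, $\rho_v$ is \emph{odd} if complex conjugation fixes a subspace of $\fg_E$ of dimension $|\Phi^+|$. At $v\mid p$, it is \emph{regular} if it is de Rham with regular Hodge--Tate cocharacters and $D_{\mathrm{cris}}(\fg_E(1))^{\varphi=1}=0$. The last condition says that $\rho_v$ is a smooth point of its potentially semistable lifting ring.

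\begin{thmalph}[See \S\ref{s:rel}]\label{C}
Let $(\rho_v)$ be an adelic lift of $\br$. If $F$ is a number field, assume that $F$ is totally real and that $\rho_v$ is odd for $v\mid\infty$ and regular for $v\mid p$. The following are equivalent.
\begin{enumerate}
\item $\sum_v\inv_v(\rho_v^*b)=0$ for every unramified $b\in H^2(\Pi,\mu_{p^\infty})$.
\item For every finite set $S$ of places and every $t$, there is a finitely ramified lift $\rho\colon\Gamma\to G(\cO)$ of $\br$ which at each $v\in S$ is congruent modulo $N_t$ to an $N$-conjugate of $\rho_v$.
\item As in (2), and in addition $\rho(\Gamma)\supset N$; at $v\mid p$, $\rho$ is de Rham with the Hodge and inertial types of $\rho_v$; and at the other finite $v\in S$, $\rho|_{I_v}$ is $N$-conjugate to $\rho_v|_{I_v}$.
\end{enumerate}
If the sum in (1) vanishes for all $b$, one can also make inertia act unipotently at every $v\nmid p\infty$ where $\rho_v$ is unramified.
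\end{thmalph}

The localizations of any global lift satisfy (1), by reciprocity. This gives the following.

\begin{coralph}\label{D}
Let $\rho_0\colon\Gamma\to G(\cO)$ be finitely ramified, with any image. In the number field case let $F$ be totally real and $\rho_0$ odd and regular. For every $n$ there is a geometric $\rho\colon\Gamma\to G(\cO)$ with $\rho\equiv\rho_0\bmod N_n$ and $\rho(\Gamma)\supset N_n$.
\end{coralph}

Over a function field, therefore, the trivial representation has a lift to $G(\Z_p)$ with open image in $\Gder$, for all $G$ and $p$. This case is singled out after \cite[Conjecture D]{FKP2}, as is the prime $2$. For an example at $2$, let $F$ be totally real and let $G$ be adjoint with $-1$ in its Weyl group. Compose the cyclotomic character with three times the half sum of the positive coroots, and take this as $\rho_0$. We get an odd regular geometric lift of the trivial mod $2$ representation with open image in $G(\Z_2)$.

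For large $p$ the obstruction can be made explicit. Let $\tilde F$ be the field cut out by $\br$ in $G/G^0$.

\begin{thmalph}[See \S\ref{s:large}]\label{E}
Let $n=1$ and $p\gg_G0$. For $G=\GL_2$ it suffices that $p\geq3$ and $|k|>3$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\mu_p\not\subset\tilde F$.
\item[(b)] $\cO$ has a uniformizer $\zeta-1$ with $\zeta$ a root of unity.
\item[(c)] $\Hom_{\Fp[\Gamma]}(\br(\fg),\br(\fg)^*)=0$.
\end{enumerate}
Then condition (1) of Theorem \ref{C} holds whenever the $\rho_v\bmod\vpi^2$ are $N$-conjugate to the localizations of a global lift modulo $\vpi^2$. In cases (a) and (c) it holds after any ramified extension of $\cO$.
\end{thmalph}

Case (c) contains Theorem \ref{A}. Case (a) shows that for connected $G$ both bulleted hypotheses there can be replaced by $\mu_p\not\subset F$. In general the obstruction is subtler than this. In Example \ref{meta} it comes from the metaplectic cover of $\SL_2$.

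We do not prove that local lifts exist, and we do not list the unramified classes for small $p$. The automorphy predicted by \cite[Conjecture D]{FKP2} is not proved here beyond Theorem \ref{B}.

\subsection{Comparison with earlier work}

Nikoloski and Patrikis \cite{NP} lift representations modulo $\vpi^n$, under hypotheses on $\br$ like those of Theorem \ref{A}. Luo \cite{Luo} proves that every $\GL_d(k)$-valued representation of a global field has a finitely ramified lift. His coefficient ring is chosen in the course of the proof, and his lifts need not be de Rham.

Our proof has two halves. The first solves a finite embedding problem with kernel $N/N_i$. The Brauer--Manin obstruction for such problems is studied in \cite{PS}. Over number fields, Demeio \cite{De}, extending \cite{HW}, proved that it is the only obstruction when the kernel is solvable. We cannot apply his theorem, because the local representations at our auxiliary primes must lift to characteristic zero. Theorem \ref{finite} is a version for $p$-groups, over all global fields, in which the auxiliary inertia is prescribed. From \cite{De} we take the plan of descending through abelian quotients, the triple variation, and the use of Smith's counting lemma. Lemma \ref{link} is a form of a construction of Shafarevich (see \cite{SchW}). Lemma \ref{formal} is modelled on Harari's formal lemma \cite{Ha}. The pairing of \S\ref{s:pair} is an arithmetic Chern--Simons invariant in the sense of \cite{Kim}.

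The second half passes to characteristic zero. It uses the doubling method of \cite{KLR,HR} and the relative deformation theory of \cite{FKP1}, with a bounded error in place of hypotheses on $\br$. The device of discarding the last few digits of a lift, and the way we shrink Selmer groups, are also in \cite[\S\S2, 10]{Luo}.

\subsection{A guide to the paper}
Sections \ref{s:pre}--\ref{s:fin} concern finite groups only. Section \ref{s:rel} proves Theorem \ref{C} and uses only Theorem \ref{finite} from them. Sections \ref{s:large} and \ref{s:aut} contain the applications.

\section{Preliminaries}\label{s:pre}

Put $\mu=\mu_{p^\infty}$ and $A^*=\Hom(A,\mu)$, and let $\kappa$ be the cyclotomic character. We write $\Gamma_v\supset I_v$ for decomposition and inertia groups. Sets $S$ of places are finite and nonempty, and contain the places above $p$ and $\infty$. The group $\Gamma_S$ is the maximal quotient of $\Gamma$ unramified outside $S$.

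Fix a generator of $\Z_p(1)$, which identifies $\mu$ with $\Q_p/\Z_p$. For $v\nmid p\infty$ let $q_v$ be the size of the residue field and $\sigma_v$ a Frobenius element. Let $\tau_v\in I_v$ map to the fixed generator. Cochains are continuous and normalized. The symbol $\pm$ denotes a sign that depends only on conventions.

We use the duality theorems and the Greenberg--Wiles formula freely \cite[Ch.~VII, VIII]{NSW}. Recall that $H^3(\Gamma,\mu)=0$. A class in $H^2_c(\Gamma_S,A)$ is given by a $2$-cocycle $\epsilon$ and local cochains $a_v$ ($v\in S$) with $da_v=\epsilon$. This group is dual to $H^1(\Gamma_S,A^*)$. Given local conditions $L_v\subset H^1(\Gamma_v,A)$, the class kills the dual Selmer group if and only if $\epsilon=dh$ for some $h$ with all $[h-a_v]\in L_v$. If $v\nmid p\infty$, $\Gamma_v$ acts trivially on $A$ and $A^*$, and $\langle\phi(\tau_v),\psi(\tau_v)\rangle=0$, then
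\begin{equation}\label{tame}
\inv_v(\phi\cup\psi)=\pm\big(\langle\phi(\tau_v),\psi(\sigma_v)\rangle-\langle\phi(\sigma_v),\psi(\tau_v)\rangle\big).
\end{equation}

\subsection{Sections}
Until the end of \S\ref{s:fin}, $\Pi$ is any profinite extension of $\Gamma$ by a finite $p$-group $P$. An open normal subgroup of $\Pi$ meeting $P$ trivially is a copy of some $\Gamma_L$. If $\mu_{|P|}\subset L$ we say that $L$ \emph{splits} $\Pi$. We fix such an inclusion $\Gamma_L\subset\Pi$ and use it for all larger fields, which are always finite and Galois over $F$.

A section of $\Pi$ restricts to a homomorphism $\Gamma_L\to P$. A local section $s_v\colon\Gamma_v\to\Pi$ is \emph{unramified} if $s_v(I_v)\subset\Gamma_L$. An \emph{adelic section} is a family $(s_v)$ of local sections, almost all unramified. If $v\nmid p\infty$ splits completely in $L$, a local section amounts to a commuting pair $(y,x)$ in $P$, the images of $\sigma_v$ and $\tau_v$.

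Let $\cC$ be a generating set of $P$, stable under conjugation by $\Pi$ and under powers prime to $p$. A local section has \emph{type $(L,\cC)$} if $v$ splits in $L$ and, for some choice of $\sigma_v$, it is $(1,x)$ with $x\in\cC$.

\begin{defn}\label{sol}
Let $(s_v)$ be an adelic section, and let $S$ contain the places where $L$ or $s_v$ is ramified. A \emph{solution} is a section $s$ of $\Pi$ such that:
\begin{enumerate}
\item for $v\in S$, $s|_{\Gamma_v}$ is $P$-conjugate to $s_v$;
\item for $v\notin S$, $s|_{\Gamma_v}$ is unramified or of type $(L,\cC)$;
\item the images of the inertia groups outside $S$ generate $P$.
\end{enumerate}
\end{defn}

\subsection{The pairing}\label{s:pair}
Let $Q\subset P$ be normal in $\Pi$, and put $\Theta=\Pi/Q$. Let $B(\Pi/\Theta)$ be the relative cohomology group $H^3(\Theta,\Pi;\mu)$. Its classes are represented by pairs $(\omega,b)$ with $\omega\in Z^3(\Theta,\mu)$, $b\in C^2(\Pi,\mu)$ and $db=\omega$. There is an exact sequence
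\[
H^2(\Theta,\mu)\to H^2(\Pi,\mu)\to B(\Pi/\Theta)\to H^3(\Theta,\mu)\to H^3(\Pi,\mu).
\]
In particular $H^2(\Pi,\mu)$ maps onto $B(\Pi/\Gamma)$.

Loday's theorem \cite{Lo}, applied to finite quotients, describes $B(\Pi/\Theta)$ by crossed modules. A class $\beta$ is the same as a central extension $Q_\beta$ of $Q$ by $\mu$, with an action of $\Pi$ which induces the given actions on $Q$ and $\mu$ and under which $Q$ acts by conjugation. The map $g\mapsto g^{|Q|}$ is the transfer $Q_\beta\to\mu$, hence a homomorphism. Its kernel $Q_\beta^0$ is an extension of $Q$ by $\mu_{|Q|}$. We say that $L$ \emph{splits} $\beta$ if $\Gamma_L$ acts trivially on $Q^0_\beta$. Such classes are inflated from $H^3(\Theta/\Gamma_L,\Pi/\Gamma_L;\mu_{|Q|})$, so they form a finite group $B_L(\Pi/\Theta)$.

Let $s$ be a section of $\Theta$ and $(s_v)$ an adelic section of $\Pi$ lifting it. Choose $\eta$ with $d\eta=s^*\omega$, and put
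\begin{equation}\label{theta}
\theta(\beta)=\sum_v\inv_v(s_v^*b-\eta).
\end{equation}
Almost all terms vanish, and by reciprocity $\theta$ is a well-defined character of $B(\Pi/\Theta)$. For $\Theta=\Gamma$ it is the Brauer--Manin pairing. It then depends only on the $P$-conjugacy classes of the $s_v$, and it vanishes for global sections. We call $(s_v)$ \emph{unobstructed over $L$} if $\theta$ kills $B_L(\Pi/\Gamma)$.

We need two rules for changing $s_v$. First, twist it by $z\in Z^1(\Gamma_v,Q)$. The pullback of $b-s_v^*b$ to $Q\rtimes\Gamma_v$ is the class of the extension $Q_\beta\rtimes\Gamma_v$. So the local term changes by the image of $z$ under the connecting map to $H^2(\Gamma_v,\mu)$. Thus, if $v\nmid p\infty$ is unramified in a field splitting $\beta$, all unramified lifts give the same term. Suppose moreover that $\Theta=\Gamma$ and that $v$ splits in $L$. Then replacing an unramified $s_v$ by $(y,x)$ changes $\theta(\beta)$ by
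\begin{equation}\label{comm}
\big([\tilde y,\tilde x]\cdot\sigma_v(\tilde x)\tilde x^{-1}\big)^{\pm1}\in\mu ,
\end{equation}
where $\tilde x,\tilde y\in P_\beta^0$ are lifts. Indeed, this element measures the failure of the relation $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{q_v}$ for the lifts.

Second, conjugate $s_v$ by $g\in P$. By the usual homotopy, $s_v^*b$ changes, up to a coboundary and a sign, by the pullback of
\begin{equation}\label{slant}
(\omega/g)(\gamma,\gamma')=\omega(g,\gamma^g,\gamma'^g)-\omega(\gamma,g,\gamma'^g)+\omega(\gamma,\gamma',g),
\end{equation}
where $\gamma^g=g^{-1}\gamma g$.

\begin{lemma}\label{formal}
Let $(s_v)$ be unobstructed over $L$, and let $L'\supset L$. We can make it unobstructed over $L'$ by replacing finitely many $s_v$, outside any given finite set, by sections of type $(L,\cC)$. Every element of $\cC$ can be made to occur in these.
\end{lemma}

\begin{proof}
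Let $\gamma\in\Gamma_L$ and $x\in\cC$. Infinitely many primes have Frobenius $\gamma$ in $L'$. By \eqref{comm}, using $(1,x)$ at one of them changes $\theta$ on $B_{L'}(\Pi/\Gamma)$ by $\beta\mapsto(\gamma(\tilde x)\tilde x^{-1})^{\pm1}$. Since $\cC$ generates $P$, the common kernel of these characters is $B_L(\Pi/\Gamma)$. So $-\theta$ is a sum of them. For the last claim use $\gamma=1$.
\end{proof}

A solution for the new adelic section, over $L'$ and with a larger $S$, is a solution for the old one. So we may enlarge $L$ whenever we wish.

\section{Lifting through an abelian kernel}\label{s:ab}

Suppose that $\Theta=A\rtimes\Gamma$ with $A$ abelian, and let $a\colon\Theta\to A$ be the tautological cocycle. We call the classes $\delta\cup a\in H^3(\Theta,\mu)$, with $\delta\in H^2(\Gamma,A^*)$, \emph{linear}. They form the second step of the Hochschild--Serre filtration, so the notion does not depend on the splitting.

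Let $(s_v)$ lift the zero section. Suppose that $h\in Z^1(\Gamma,A)$ and that $h|_{\Gamma_v}=da_v$ for every $v$. Conjugating each $s_v$ by a lift of $a_v$ gives an adelic section lifting $h$. We call this a \emph{locally trivial change}. It is a \emph{loop} at $v$ if $h=0$ and only $a_v\in A^{\Gamma_v}$ is nonzero.

\begin{lemma}\label{linear}
\begin{enumerate}
\item For $\beta=(\delta\cup a,b)$, the effect of a locally trivial change on $\theta(\beta)$ is additive in $(h,(a_v))$. If it is always zero, then $\delta=0$.
\item Every equivariant alternating form $A\times A\to\mu$ is the commutator form of a class in $H^2(\Theta,\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{slant} the effect is $\sum_v\inv_v(\delta\cup a_v-\eta)$, where $d\eta=\delta\cup h$. If all loops have no effect, then $\delta$ is locally trivial, by local duality. The sum is then the Poitou--Tate pairing of the locally trivial classes $\delta$ and $h$, and that pairing is perfect.

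(2) Such a form is an element of $H^2(A,\mu)^\Gamma$. Let $\delta\in H^2(\Gamma,A^*)$ be its image under $d_2$. Then $\delta\cup a$ is a coboundary $db$ on $\Theta$. Apply (1) with $\Pi=\Theta$, where $\beta=0$, to get $\delta=0$. The differential $d_3$ lands in $H^3(\Gamma,\mu)=0$.
\end{proof}

For a $\Gamma$-module $X$ let $X_\kappa$ be the largest quotient on which $\Gamma$ acts by $\kappa$. Its characters are the equivariant maps $X\to\mu$. Let $m>1$ be a power of $p$, let $\mu_m\subset L$, and put $\Lambda=(\Z/m)[\Gal(L/F)]$. Give $\Lambda$ the anti-involution $\bar g=\kappa(g)g^{-1}$. For $\Lambda$-modules $A,A'$ we have $tx\otimes y=x\otimes\bar ty$ in $(A\otimes A')_\kappa$. In particular $(\Lambda\otimes A)_\kappa=A$.

\begin{lemma}\label{link}
Let $S$ contain the places ramified in $L$. Let $v_1,\dots,v_r\notin S$ split in $L$, and let $t_j\in\Lambda$. There are $m+1$ further primes $w$, split in $L$, and a class $f\in H^1(\Gamma,\Lambda)$ such that:
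\begin{enumerate}
\item $f$ is locally trivial on $S$, is unramified away from the $w$, and has $f(\sigma_{v_j})=t_j$;
\item $f(\tau_w)=1$ and $f(\sigma_w)\in\Z/m$ for each $w$;
\item $h(\sigma_w)=\sum_j\bar t_jh(\tau_{v_j})$ for each $w$, each $\Lambda$-module $A$ and each $h\in H^1(\Gamma_{S\cup\{v_j\}},A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $(w,f)$ a \emph{prime class} if $w$ is a single new prime split in $L$, $f$ satisfies (1), and $f(\tau_w)=1$. We have $H^1(\Gamma,\Lambda)=L^\times/L^{\times m}$. Each ray class of $L$ modulo $m$-th powers contains infinitely many primes split over $F$. So prime classes exist, and their Frobenius values at finitely many more split primes can be prescribed. Reciprocity and \eqref{tame} give (3) for every prime class. For two prime classes they give $f(\sigma_{w'})=\overline{f'(\sigma_w)}$.

We claim that $f(\sigma_w)\in d+\bar d+\Z/m$ for some $d\in\Lambda$. Let $\phi$ be an equivariant alternating form on $\Lambda$. Adjoin to a central $\mu_m$ generators $e_g$, for $g\in\Gal(L/F)$, with $e_g^m=1$ and $[e_g,e_{g'}]=\phi(g,g')$. This is a central extension of $\Lambda$, and $\Gamma$ acts on it by permuting the $e_g$. So we get a class in $H^2(\Lambda\rtimes\Gamma,\mu_m)$. Its pullback by $f$ is locally trivial away from $w$, and has invariant $\pm\phi(1,f(\sigma_w))$ at $w$. This invariant must vanish, for every $\phi$. Hence $f(\sigma_w)\in\Lambda=(\Lambda\otimes\Lambda)_\kappa$ lies in the span of the elements $x\otimes x=\bar xx$. The claim follows.

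Now choose prime classes one at a time, keeping a list for each $d\in\Lambda$. For every current list $w_1,\dots,w_l$, with label $d$, require the next class $f$ to satisfy $f(\sigma_{w_l})=-d$. If $l=m$, require also $f(\sigma_{w_1})=-\bar d$. Require $f$ to vanish at the other primes of the list. Then append $(w,f)$ to one list whose label satisfies $f(\sigma_w)\in d+\bar d+\Z/m$.

Eventually some list has length $m+1$. The sum of its classes satisfies (1), since $m+1\equiv1\bmod m$. At each prime of this list, the two neighbours in the cyclic order contribute $-d$ and $-\bar d$. This gives (2).
\end{proof}

\begin{prop}\label{abelian}
If $P=A$ is abelian, every adelic section that is unobstructed over $L$ has a solution.
\end{prop}

\begin{proof}
\emph{Step 1. There is a section that satisfies Definition \ref{sol}(1) and is ramified outside $S$ only at primes $v_j$ split in $L$, where it is $(y_j,x_j)$ with $x_j\in\cC$. Every element of $\cC$ occurs among the $x_j$.}

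A set-theoretic section of $\Pi/\Gamma_L\to\Gal(L/F)$ gives $\epsilon\in Z^2(\Gamma_S,A)$ and $\alpha\in C^1(\Pi,A)$ with $d\alpha=\epsilon$. Let $S'\supset S$ contain the places where $s_v$ is ramified. The class $(\epsilon,(s_v^*\alpha))\in H^2_c(\Gamma_{S'},A)$ is the obstruction to finding a section unramified outside $S'$ and conjugate to the $s_v$ on $S'$. Its value on $\psi\in H^1(\Gamma_{S'},A^*)$ is $\pm\theta$ of the class $\psi\cup(\epsilon,\alpha)$.

By Lemma \ref{formal}, after inserting sections of type $(L,\cC)$ at a set of primes $S'\setminus S$, we may assume that the obstruction kills the finite group $H^1(\Gamma_S,A^*)$. This group is the annihilator of the unramified classes at $S'\setminus S$. So twisting by such classes removes the obstruction.

\emph{Step 2.} In particular $\Pi\cong A\rtimes\Gamma$. Enlarge $L$ so that $\Gamma_L$ lies in the factor $\Gamma$. By Lemma \ref{linear} we may also assume that every equivariant alternating form on $A$ is the commutator form of a class split by $L$. Repeat Step 1 to get a cocycle $s$. Both $s$ and $(s_v)$ pair to zero with these classes. By \eqref{comm}, all the forms kill
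\[
\xi=\sum_jx_j\otimes y_j\in(A\otimes A)_\kappa .
\]
Hence $\xi$ is an integral combination of elements $z\otimes z$ and $x\otimes z+z\otimes x$, with $z\in\cC$ and $x\in A$.

\emph{Step 3.} Take $m=|A|$. Given $z\in\cC$ and elements $t_j\in\Lambda$, add $fz$ to $s$, with $f$ as in Lemma \ref{link}. Put $x=\sum\bar t_jx_j$. This move replaces $y_j$ by $y_j+t_jz$. It creates $m+1$ new primes, at each of which the section is $(x,z)$ for a suitable Frobenius element. We add these to the $v_j$. Then $\xi$ changes by $x\otimes z+z\otimes x$, and $x$ can be any element of $A$. Changing the Frobenius element at a prime with $x_j=z$ changes $\xi$ by any multiple of $z\otimes z$. So we can arrange that $\xi=0$.

Let $J$ be the kernel of the surjection $\Lambda^r\to A$ given by the $x_j$. The sequence
\[
(J\otimes A)_\kappa\to A^r\to(A\otimes A)_\kappa
\]
is exact. Thus $-(y_j)$ is a sum of vectors $(t_jz)$ with $z\in\cC$ and $\sum\bar t_jx_j=0$. The corresponding moves make every $y_j$ zero, and create only primes of type $(L,\cC)$.
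\end{proof}

\section{Lifting to finite level}\label{s:fin}

\begin{thm}\label{finite}
Suppose that $P=P_0\supset P_1\supset\dots\supset P_l=1$ are normal in $\Pi$, and that each $P_i/P_{i+1}$ is abelian and generated by the image of $\cC\cap P_i$. Then every adelic section that is unobstructed over $L$ has a solution.
\end{thm}

Put $Q=P_1$, $A=P/Q$ and $\Theta=\Pi/Q$, and let $\bar\cC$ be the image of $\cC$ in $A$. Call a pair $(s,(s'_v))$ \emph{admissible} if:
\begin{itemize}
\item $s$ is a solution for $\Theta$, and $(s'_v)$ is an adelic section of $\Pi$ lifting it;
\item $s'_v$ is $P$-conjugate to $s_v$ on $S$, and is unramified or of type $(L,\cC)$ elsewhere.
\end{itemize}

\begin{prop}\label{step}
For every finite subgroup $B\subset B(\Pi/\Theta)$ there is an admissible pair with $\theta(B)=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{finite}, given Proposition \ref{step}]
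Take $B=B_L(\Pi/\Theta)$. Let $\Pi_s\subset\Pi$ be the preimage of $s(\Gamma)$. It is an extension of $\Gamma$ by $Q$. It is split by the field $L_s$ cut out by $s\colon\Gamma_L\to A$. This map is onto, so $\Pi_s/\Gamma_{L_s}=\Pi/\Gamma_L$. Thus for $\beta\in B_{L_s}(\Pi_s/\Gamma)$, the action of $\Pi_s$ on $Q_\beta^0$ extends to $\Pi$, and $\beta$ is the restriction of a class in $B$. Hence $(s'_v)$ is an adelic section of $\Pi_s$ that is unobstructed over $L_s$. Add its ramified places to $S$ and apply induction on $l$, with the set $\cC\cap Q$.
\end{proof}

To prove the proposition we need to understand $H^3(A\rtimes\Gamma,\mu)$. For a class $\omega$ in it, put
\[
t_\omega(x_1,x_2,x_3)=\sum_{\pi\in S_3}\mathrm{sgn}(\pi)\,\omega(x_{\pi1},x_{\pi2},x_{\pi3}).
\]
This is an equivariant alternating trilinear form on $A$. For $x\in A^{\Gamma_v}$, formula \eqref{slant} defines $\omega/x\in H^2(\Gamma_v,\mu)$. It is the K\"unneth component of the pullback of $\omega$ to $\Z\times\Gamma_v$, where $1\in\Z$ maps to $x$.

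For a large power $m$ of $p$ and a large finite quotient $\Delta$ of $\Gamma$, consider
\[
U=\bigoplus_{x\in\bar\cC}(\Z/m)[\Delta]e_x\longrightarrow A,\qquad e_x\mapsto x .
\]
We always take the field cut out by $\Delta$ to contain $\mu_m$. As generating set of $U$, or of a power of $U$, we use the unit multiples of the basis vectors $ge_x$.

\begin{lemma}\label{die}
Suppose that $t_\omega=0$, and that $\omega/x=0$ for all real $v$ and all $x\in A^{\Gamma_v}$. Then $\omega$ pulls back to zero on $U\rtimes\Gamma$ once $m$ and $\Delta$ are large.
\end{lemma}

\begin{proof}
It suffices to prove this in the limit $U_\infty=\Z_p[[X]]$, where $X=\Gamma\times\bar\cC$. The group $H^q(U_\infty,\mu)$ is the module $C_q$ of locally constant alternating functions $X^q\to\mu$. The image of $\omega$ in $C_3$ is given by $t_\omega$, so it is zero. The module $C_1$ is coinduced, and $H^3(\Gamma,\mu)=0$. So the pullback of $\omega$ is determined by a class in $H^1(\Gamma,C_2)$.

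Now $C_2$ consists of the compactly supported sections of a sheaf on the space of two-element subsets of $X$. This space has a basis of $\Gamma$-stable compact open neighbourhoods for each orbit. By Shapiro's lemma and compactness, a class in $H^1(\Gamma,C_2)$ vanishes if, for each subset $\{e,e'\}$, it vanishes in the cohomology of the stabilizer with coefficients in the stalk. As $\Gamma$ acts freely on $X$, a nontrivial stabilizer is generated by an involution $c$ with $e'=ce$. This $c$ is a complex conjugation. So it suffices to show that $\omega$ vanishes on $(\Z_pe\oplus\Z_pce)\rtimes\langle c\rangle$.

We may replace $\Z_p$ by $\Z$ without changing the cohomology. The resulting group acts on $\mathbb R^2$. It acts freely away from one orbit of mirror lines, and the stabilizer of one such line is $\Z(e+ce)\times\langle c\rangle$. The quotient space has dimension two, so restriction to this stabilizer is injective on $H^3$. Finally,
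\[
H^3(\Z\times\langle c\rangle,\mu)=H^3(\langle c\rangle,\mu)\oplus H^2(\langle c\rangle,\mu).
\]
The first summand is zero, and the component of $\omega$ in the second is some $\omega/x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
\emph{Step 1. A first admissible pair.}
Let $B_0$ be the kernel of $B\to H^3(\Theta,\mu)$. Its classes come from $B(\Pi/\Gamma)$. Enlarge $L$ so that it splits $B$ and so that $B_0$ comes from $B_L(\Pi/\Gamma)$. The image of $(s_v)$ in $\Theta$ is unobstructed over $L$, so it has a solution $s$ by Proposition \ref{abelian}. Local sections that are unramified or of type $(L,\bar\cC)$ lift to local sections of the same kind. So admissible pairs exist. By \eqref{comm}, each of them has $\theta(B_0)=0$.

We may therefore view $\theta$ as a character of $\Omega=B/B_0\subset H^3(\Theta,\mu)$. We modify the pair several times, and always use the current $s$ to write $\Theta=A\rtimes\Gamma$. Let $\Omega'\subset\Omega$ consist of the classes with $\omega/x=0$ at all real places. Let $\Omega''\subset\Omega'$ consist of those that also have $t_\omega=0$. These subgroups do not depend on the admissible pair. Loops at real places change $\theta$ by an arbitrary character of $\Omega/\Omega'$. So it is enough to arrange that $\theta(\Omega')=0$.

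\emph{Step 2. Linear classes.} By Lemma \ref{linear}, a locally trivial change makes $\theta$ vanish on the linear classes in $\Omega''$.

\emph{Step 3. A formula on $\Omega''$.}
Choose $U$ on which $\Omega''$ dies, and put $U_0=\ker(U\to A)$. For each $(\omega,b)\in B$ over $\Omega''$, choose $b'\in C^2(U\rtimes\Gamma,\mu)$ with $db'=\omega$. The pair $(\omega,b')$ defines a central extension $\tilde U_0$ of $U_0$ with an action of $U\rtimes\Gamma$. This gives an equivariant pairing
\[
\lambda_\omega\colon U\times U_0\to\mu,\qquad \lambda_\omega(u,y)=u(\tilde y)\tilde y^{-1}.
\]
Also $b-b'$ is a $2$-cocycle on $\Pi^\sharp=\Pi\times_\Theta(U\rtimes\Gamma)$. Choose $L'\supset L$ such that $s$ is trivial on $\Gamma_{L'}$ and $L'$ splits $\Pi^\sharp$ and these cocycles. Enlarge $S$ to contain all places where $L'$ or the current pair is ramified.

Let $h\in Z^1(\Gamma,U)$ vanish identically on $\Gamma_v$ for $v\in S$. Suppose that it is ramified only at primes $w$ split in $L'$, where $h(\tau_w)=e_w$ is in our generating set and $h(\sigma_w)=y_w\in U_0$. Add the image of $h$ to $s$. Keep the local lifts on $S$, take lifts of type $(L,\cC)$ at the $w$, and take unramified lifts elsewhere. The new pair is admissible. In \eqref{theta} we may take $\eta=h^*b'$. Applying \eqref{comm} to $\Pi^\sharp$ shows that
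\begin{equation}\label{change}
\theta(\omega)\ \text{ changes by }\ \pm\sum_w\lambda_\omega(e_w,y_w)\qquad(\omega\in\Omega'').
\end{equation}

A solution $h$ supplied by Proposition \ref{abelian} will only restrict to a coboundary $du$ on $\Gamma_v$. But $h(\Gamma_{L'})=U$, so there is $\gamma\in\Gamma_{L'}$ with $h(\gamma)=u$. Then $h$ vanishes identically on $\gamma\Gamma_v\gamma^{-1}$. We use this decomposition group instead, and transport the local lift by $\gamma\in\Pi$. This affects neither admissibility nor $\theta$, and we do it from now on without comment.

\emph{Step 4. Killing $\theta$ on $\Omega''$.}
Let $\mathcal K$ be the kernel of $(U\otimes U_0)_\kappa\to(\wedge^2U)_\kappa$. Write $\xi\in\mathcal K$ as $\sum_xe_x\otimes y_x$, and choose primes $w_x\notin S$ split in $L'$. Consider the adelic section of $U\rtimes\Gamma$ that is $(y_x,e_x)$ at $w_x$ and zero elsewhere. It is unobstructed over $L'$ by \eqref{comm}. Take a solution $h$. By \eqref{change}, it changes $\theta|_{\Omega''}$ by $\omega\mapsto\pm\lambda_\omega(\xi)$. These characters form a group. In view of Step 2, it suffices to show that a class $\omega$ killed by all of them is linear.

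For such an $\omega$, the pairing $\lambda_\omega$ extends to an equivariant alternating form on $U$. By Lemma \ref{linear} we can change $b'$ by a cocycle so that $\lambda_\omega=0$. Then $\tilde U_0$ is abelian and $U$ acts trivially on it. So it is an extension of $\Gamma$-modules, with a class $\psi\in H^1(\Gamma,U_0^*)$. The class of the extension $U\rtimes\Gamma\to\Theta$ is $\partial a\in H^2(\Theta,U_0)$. Hence $\omega=\pm\psi\cup\partial a=\pm\partial\psi\cup a$, which is linear.

\emph{Step 5. Killing $\theta$ on $\Omega'$.}
Now $\theta|_{\Omega'}$ lies in the dual $Z$ of $\Omega'/\Omega''$. For large $r$ we have $|Z|^{3r^2}(|Z|-1)^{r^3}<|Z|^{r^3}$. So there is a function $g\colon\{1,\dots,r\}^3\to Z$ such that every function of the form
\begin{equation}\label{smith}
g(i,j,k)+f_1(i,j)+f_2(i,k)+f_3(j,k)
\end{equation}
has a zero. We will construct a grid of admissible pairs on which $\theta|_{\Omega'}$ has this form.

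We first need an identity of cochains. On $A^3\rtimes\Gamma$ let $\pi_i$ be the endomorphism killing the $i$-th copy of $A$, and put $D=\prod_i(1-\pi_i^*)$. This idempotent projects onto the cochains that vanish whenever one of the three coordinates is identically zero. By the K\"unneth formula, $D$ kills $H^q(A^3,\mu)$ for $q\leq2$, and $DH^3(A^3,\mu)=\Hom(A^{\otimes3},\mu)$. So $DH^3(A^3\rtimes\Gamma,\mu)$ injects into the latter group. Let $\mathrm{add}\colon A^3\rtimes\Gamma\to\Theta$ be the sum map and $a_1,a_2,a_3$ the tautological cocycles. Comparing trilinear forms gives
\begin{equation}\label{cross}
D\,\mathrm{add}^*\omega=t_\omega(a_1\cup a_2\cup a_3)+d\chi_\omega,\qquad D\chi_\omega=\chi_\omega .
\end{equation}
Remake the choices of Step 3 for the current $s$. Take $L'$ so large that it splits $U^{2r}\rtimes\Gamma$ and that the $\chi_\omega$ factor through $A^3\rtimes\Gal(L'/F)$. Since $t_\omega$ determines $\omega$ in $\Omega'/\Omega''$, we can write
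\[
g(i,j,k)(\omega)=\sum_{x\in\bar\cC}t_\omega(\xi_{ijkx}\otimes e_x),\qquad \xi_{ijkx}\in U\otimes U .
\]

Let $(h_1,\dots,h_r,h'_1,\dots,h'_r)$ be a solution, over $L'$, for the zero adelic section of $U^{2r}\rtimes\Gamma$. At each of its ramified primes only one component is nonzero. So each $h_i\cup h'_j\in H^2(\Gamma,U\otimes U)$ is locally trivial. The module $U\otimes U$ is free over $(\Z/m)[\Delta]$, so the Hasse principle for Brauer groups gives $h_i\cup h'_j=d\epsilon_{ij}$. For $\gamma,\gamma'\in\Gamma_{L'}$,
\[
\epsilon_{ij}([\gamma,\gamma'])=\pm\big(h_i(\gamma)\otimes h'_j(\gamma')-h_i(\gamma')\otimes h'_j(\gamma)\big).
\]
The $\epsilon_{ij}$ are additive on $[\Gamma_{L'},\Gamma_{L'}]$, and $\Gamma_{L'}$ maps onto $U^{2r}$. So there are elements $\gamma_{kx}\in[\Gamma_{L'},\Gamma_{L'}]$ with $\epsilon_{ij}(\gamma_{kx})=\pm\xi_{ijkx}$ for all $i$ and $j$.

Let $L''\supset L'$ be a field through whose Galois group all $h_i$, $h_j'$ and $\epsilon_{ij}$ factor. Let $S''\supset S$ contain its ramified places. Choose distinct primes $w_{kx}\notin S''$ with Frobenius $\gamma_{kx}$ in $L''$. Consider the adelic section of $U^r\rtimes\Gamma$ that is $(0,e_x)$ in the $k$-th factor at $w_{kx}$, and zero elsewhere. For any class $\beta$, the group $\Gamma_{L'}$ acts on $(U^r)^0_\beta$ through the abelian group $\Hom(U^r,\mu)$. So $\gamma_{kx}$ acts trivially, and by \eqref{comm} this adelic section is unobstructed over $L''$. Let $(h_1'',\dots,h_r'')$ be a solution over $L''$.

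Fix a lift of type $(L,\cC)$ at each prime where one of the $3r$ cocycles ramifies. For a triple $(i,j,k)$ and $J\subset\{1,2,3\}$, add to $s$ those of $h_i,h'_j,h''_k$ whose positions are in $J$. By Step 3 this gives an admissible pair, with character $\theta_J$. By \eqref{change}, $\theta_J|_{\Omega'}\in Z$.

We compute $\sum_J(-1)^{3-|J|}\theta_J(\omega)$. By \eqref{cross} and reciprocity, the alternating sum of the cochains $\eta$ in \eqref{theta} may be replaced by
\[
(h_i,h'_j,h''_k)^*\chi_\omega+t_\omega(\epsilon_{ij}\cup h''_k).
\]
At a place outside $S''$ where all $3r$ cocycles are unramified, the local term is unramified, hence zero. At every other place one of $h_i,h'_j,h''_k$ vanishes identically. There the terms $s_v^*b$ cancel in pairs, and the pullback of $\chi_\omega$ is zero. What remains is $-t_\omega(\epsilon_{ij}\cup h''_k)$. This vanishes on $S''$, where $h''_k=0$, and at primes split in $L''$, where $\epsilon_{ij}=0$. So only the primes $w_{kx}$ contribute. By \eqref{tame}, with the right choice of sign above, the total is $g(i,j,k)(\omega)$.

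Each $\theta_J$ depends only on the indices in the positions $J$. Therefore $\theta_{\{1,2,3\}}|_{\Omega'}$ has the form \eqref{smith}, and it vanishes for some $(i,j,k)$.
\end{proof}

\section{Relative deformation theory}\label{s:rel}

We return to the setting of \S\ref{s:setup}. Let $Z_0$ be a torsion-free congruence subgroup of the connected centre of $G^0$. Then $Z_0\times N$ is open and normal in $G(\cO)$. Let $L_0$ be the fixed field of $\br^{-1}(Z_0N/N)$. Lifting $\br|_{\Gamma_{L_0}}$ to $Z_0$ embeds $\Gamma_{L_0}$ as a normal subgroup of $\Pi$ that centralizes $N$. So the language of \S\ref{s:pre} applies to each $\Pi/N_i$. We call a section of $\Pi/N_i$ a \emph{lift of level $i$}. It is \emph{full} if it maps $\Gamma_{L_0(\mu)}$ onto $N/N_i$.

Choose $i_1$ such that $N_{i_1}$ lies in the Frattini subgroup of $N$ and is isomorphic to the corresponding subgroup of $\tilde G(\cO)$. For $i\geq i_1$, fullness depends only on the reduction to level $i_1$.

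For an integer $M$ put $R=\cO/\vpi^M$ and $W=\fg/\vpi^M$. If $j\geq\max(M,i_1)$ then $N_j/N_{j+M}\cong W$, and we write its elements as $1+\vpi^jY$. Group the simple factors of $\fg$ into $\Pi$-orbits. This decomposes $W$ as a direct sum, and $V$ will always denote one of the summands. We identify $V^*$ with $\Hom_R(V,R)(1)$ and treat the duality pairings as $R$-valued.

\begin{lemma}\label{bounds}
There is a constant $C\geq n$, independent of $M$, with the following properties. Take a full lift of level $i\geq\max(M,i_1)$, and let $K$ be the field it cuts out over $L_0(\mu)$.
\begin{enumerate}
\item $H^0(\Gamma,V^*)$ has length at most $C$, and $\vpi^C$ kills $H^1(\Gal(K/F),V)$ and $H^1(\Gal(K/F),V^*)$.
\item The image of $\Z_p[\Gamma]$ in $\End_R(V)\times\End_R(V^*)$ contains $\vpi^C$ times this ring.
\end{enumerate}
\end{lemma}

\begin{proof}
By fullness, $\Gal(K/L_0)=N/N_i\times\kappa(\Gamma_{L_0})$. By Lazard \cite[Ch.~V]{Laz} and Whitehead's lemma, the groups $H^q(N,\fg)$ are finitely generated over $\Z_p$, and are finite for $q\leq1$. The same holds for the dual lattice. So $H^0$ and $H^1$ of $N$ with coefficients in $V$ or $V^*$ have bounded order. Inflation and restriction give (1).

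The simple factors of $\fg_E$ are pairwise non-isomorphic simple $\Q_p[N]$-modules with endomorphism ring $E$. So $\Z_p[N]$ has open image in the product of their $\cO$-endomorphism rings. Since $\Gamma$ permutes the factors in $V$ transitively, (2) holds for $V$ and for $V^*$ separately. An element $(1,x)\in\Gal(K/L_0)$ with $x\neq1$ fixed acts as $1$ on $V$ and as $x$ on $V^*$. This separates the two.
\end{proof}

From now on $M=8C+2$.

\subsection{Local conditions}

\begin{defn}
A \emph{local condition of depth $j_0$} at $v$ consists of a compact set $\cX_v$ of local lifts, all congruent modulo $N_M$, and a free $R$-submodule $\cT_v\subset Z^1(\Gamma_v,W)$. We require that:
\begin{itemize}
\item $\cT_v$ contains the coboundaries and is the direct sum of its $V$-components $\cT_v(V)$;
\item for $j\geq j_0$, $\rho'\in\cX_v$ and $\phi\in\cT_v$, the homomorphism $(1+\vpi^j\phi)\rho'$ modulo $N_{j+M}$ is the reduction of a member of $\cX_v$.
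\end{itemize}
\end{defn}

An $N$-conjugate of a local condition is a local condition of the same depth.

\begin{lemma}\label{local}
Let $\rho_v$ ($v\in S$) be as in Theorem \ref{C}, and fix $t$. Each $\rho_v$ lies in a local condition whose members are congruent to $\rho_v$ modulo $N_t$ and have the local properties in Theorem \ref{C}(3). Moreover $\sum_{v\in S}(\rk\cT_v(V)-\rk V)=0$ for each $V$.
\end{lemma}

\begin{proof}
The lifts at $v$ factor through a topologically finitely generated group. Using the images of generators, we view those near $\rho_v$ as points near $0$ in a power of $\fg$. Suppose an $E$-analytic submanifold of lifts passes through $\rho_v$. Suppose also that its tangent space contains the coboundaries and respects the decomposition of $\fg_E$. Near $\rho_v$ it is the graph, over its tangent space, of a function with derivative zero at the origin. So a small enough closed ball in it is a local condition of some depth. Here $\cT_v$ is the reduction of the lattice of integral tangent vectors. It remains to give the manifolds.

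Let $v\nmid p\infty$. Multiply $\rho_v(\sigma_v)$ by elements of $N$ centralizing $\rho_v(I_v)$, keeping $\rho_v|_{I_v}$ fixed. Then conjugate by elements in a slice of $N$ transverse to this centralizer. This parametrization is an immersion at $\rho_v$. Its tangent space consists of the cocycles with unramified class, so $\rk\cT_v(V)=\rk V$.

Let $v$ be real, and take the conjugates of $\rho_v$. Let $n_V$ be the number of positive roots in $V$. Any involution fixes at least $n_V$ dimensions of the corresponding summand of $\fg_E$, so oddness forces equality. Thus $\rk\cT_v(V)=\rk V-n_V$.

Let $v\mid p$. Consider the potentially semistable lifts with the multiplier, Hodge type and inertial type of $\rho_v$. The generic fibre of their lifting ring is equidimensional of dimension $\dim\fg_E+[F_v:\Q_p]|\Phi^+|$ \cite[Theorem 3.3.3]{BG}. Its tangent space at $\rho_v$ consists of the cocycles with class in $H^1_g$. By \cite[\S3]{BK} and regularity, the $V$-component of this space has dimension $\rk V+[F_v:\Q_p]n_V$. So $\rho_v$ is a smooth point, and we take the nearby $E$-points. Summing the ranks gives the last claim.
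\end{proof}

The depths in Lemma \ref{local} are uncontrolled. At the remaining auxiliary primes we need a uniform depth. Let $T\subset\tilde G$ be a split maximal torus and $\lambda$ the sum of the positive coroots. For each $V$ fix a simple root $\alpha$ in it, with root vector $X$. Let $\alpha'$ be the primitive character of which $\alpha$ is a multiple. We view $\alpha'$ also as a linear form on $\fg$ that vanishes on the root spaces.

Choose $y_0\in1+p^M\Z_p$ with $y_0\neq1$ and $y_0^2\in\kappa(\Gamma_{L_0})$. Put $y=y_0^{p^M}$. Choose $D\geq M$ such that $\beta(\lambda(y))\not\equiv1\bmod\vpi^D$ for all roots $\beta$. Put
\[
i_0=\max(i_1+M,\ D+2M).
\]
Take a full lift of level $i\geq i_0$. A prime $w$ split in $L_0$ is \emph{good} for it if the lift is unramified at $w$, $\sigma_w$ maps to $\lambda(y)\in N/N_i$, and $q_w=y_w^2$ with $y_w\equiv y\bmod p^{i+M}$. Then $\Gamma_w$ acts trivially on $W$ and $W^*$.

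\begin{lemma}\label{good}
Let $w$ be good, and fix $V$. The unramified lift $\sigma_w\mapsto\lambda(y_w)$ lies in a local condition of depth $D+M$ with
\[
\cT_w=\{\phi\in\Hom(\Gamma_w,W):\ \phi(\tau_w)\in RX,\ \alpha'(\phi(\sigma_w))=0\}.
\]
Inertia acts unipotently in its members, and each component of $\cT_w$ has the same rank as the corresponding summand of $W$.
\end{lemma}

\begin{proof}
Take the $N_M$-conjugates of the lifts $\sigma_w\mapsto t'$, $\tau_w\mapsto u_\alpha(x)$. Here $x\in\vpi^{D+M}\cO$, and $t'$ differs from $\lambda(y_w)$ by an element of $\ker\alpha'\cap N_D$. These are homomorphisms because $\alpha(t')=q_w$.

Let $j\geq D+M$ and $\phi\in\cT_w$. We realize $\phi(\tau_w)$ by changing $x$, and the toral part of $\phi(\sigma_w)$ by changing $t'$. For the root components we use
\[
u_\beta(z)t'u_\beta(-z)=u_\beta\big((1-\beta(t'))z\big)t' .
\]
The required $z$ lie in $\vpi^{j-D}\cO$. The conjugating elements therefore lie in $N_M$, and they centralize $N_{D+M}$ modulo $N_{j+M}$. So they have no other effect.
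\end{proof}

\begin{lemma}\label{cheb}
Let $H\subset H^1(\Gamma,V)$ and $H'\subset H^1(\Gamma,V^*)$ be finite submodules, with $R$-linear forms $f$ and $f'$ on them. There are infinitely many good primes $w$ such that
\[
\alpha'(\phi(\sigma_w))=\vpi^{2C}f(\phi),\qquad\langle X,\psi(\sigma_w)\rangle=\vpi^{2C}f'(\psi)\qquad(\phi\in H,\ \psi\in H').
\]
\end{lemma}

\begin{proof}
By fullness some $\gamma_0\in\Gamma_{L_0}$ maps to $(\lambda(y_0),y_0^2)\in\Gal(K/L_0)$. It acts trivially on $V$ and $V^*$, so every cocycle vanishes on $\gamma=\gamma_0^{p^M}$.

Write $\vee$ for the $R$-dual. Evaluation maps $\Gamma_K$ onto a $\Z_p[\Gamma]$-submodule $I$ of $(H^\vee\otimes V)\oplus(H'^\vee\otimes V^*)$. By Lemma \ref{bounds}(2), $I$ contains $\vpi^CJ\otimes V$, where $J\subset H^\vee$ is generated by the coordinates of the first components of $I$. The annihilator of $J$ consists of classes that vanish on $\Gamma_K$. So $J\supset\vpi^CH^\vee$ by Lemma \ref{bounds}(1). The same holds for $H'$. Now apply Chebotarev's theorem to $\gamma g$ for a suitable $g\in\Gamma_K$.
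\end{proof}

\subsection{Raising the level}

A \emph{system of level $i\geq i_0$} is a full lift $\rho_i$ of level $i$, unramified outside a finite set $\Sigma\supset S$, with the following data. At each $v\in\Sigma$ there is a local condition with a member $\rho'_v$ that reduces to $\rho_i|_{\Gamma_v}$. Up to $N$-conjugacy, the conditions are those of Lemma \ref{local} on $S$ and those of Lemma \ref{good} elsewhere.

Choose a set-theoretic section of $\Pi/N_{i+M}\Gamma_{L_0}\to\Pi/N_i\Gamma_{L_0}$ that preserves $1$ and $\lambda(y)$. It lifts $\rho_i$ to a map $\tilde\rho\colon\Gamma\to\Pi/N_{i+M}$. Write
\[
\tilde\rho(\gamma\gamma')=(1+\vpi^i\epsilon(\gamma,\gamma'))\tilde\rho(\gamma)\tilde\rho(\gamma'),\qquad \rho'_v=(1+\vpi^ia_v)\tilde\rho|_{\Gamma_v}.
\]
This defines a class $o=(\epsilon,(a_v))\in H^2_c(\Gamma_\Sigma,W)$. Put $j=i+1-M$. Suppose a $1$-cochain $h$ satisfies
\begin{equation}\label{back}
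dh=\vpi^{M-1}\epsilon .
\end{equation}
Then $\rho_{i+1}=(1+\vpi^jh)\tilde\rho$ is a full lift of level $i+1$, congruent to $\rho_i$ modulo $N_j$. Its restriction to $\Gamma_v$ is $(1+\vpi^j(h-\vpi^{M-1}a_v))\rho'_v$.

\begin{prop}[Doubling]\label{double}
If there is a system of level $i$, there is one of level $i+1$, with a larger $\Sigma$.
\end{prop}

\begin{proof}
We solve \eqref{back} with $h-\vpi^{M-1}a_v$ a coboundary for each $v\in\Sigma$. For each $V$ we allow ramification at two new good primes, where we require $h(\tau_w)\in RX$ and $\alpha'(h(\sigma_w))=0$. This suffices. At the old places $\rho_{i+1}$ is then conjugate to $\rho'_v$. At the new ones $\tilde\rho(\sigma_w)=\lambda(y_w)$, so Lemma \ref{good} applies. The summands can be treated separately, with distinct primes, so we work with one $V$.

Apply Lemma \ref{cheb} to $H=H^1(\Gamma_\Sigma,V)$ and $H'=H^1(\Gamma_\Sigma,V^*)$, with $f=0$ and $f'=\pm o$. Let $w_1$ be the resulting prime. Choose a finite Galois extension $K_1$ of $F$, unramified outside $\Sigma$, in which Frobenius determines both goodness and the values of $H$ and $H'$. Let $w$ be any prime with the same Frobenius in $K_1$ as $w_1$. Duality gives two objects on $\Gamma_{\Sigma\cup\{w\}}$:
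\begin{itemize}
\item a cochain $h_w$ with $dh_w=\vpi^{2C}\epsilon$ and $h_w(\tau_w)=X$, such that $h_w-\vpi^{2C}a_v$ is a coboundary for $v\in\Sigma$;
\item a $V^*$-valued cocycle $\eta_w$ with $\eta_w(\tau_w)=\alpha'$.
\end{itemize}
Put $\ell_w=\alpha'(h_w(\sigma_w))$ and $z=\vpi^{M-1-2C}$. On $\Gamma_{K_1}$ the pair $(h_w,\eta_w)$ is an equivariant homomorphism. By Lemma \ref{bounds}(2), it maps the normal closure of $I_w$ onto a group containing $\vpi^C(V\oplus V^*)$. Since $z\in\vpi^CR$, this normal closure has an element $g_w$ with
\[
\alpha'(h_w(g_w))=\big((1+z)^{-1}-1\big)\ell_w,\qquad\langle X,\eta_w(g_w)\rangle=z\ell_w .
\]

Define $w_2,w_3,\dots$ inductively. Choose $w_{k+1}$ with Frobenius $\sigma_{w_k}g_{w_k}$ in the compositum of $K_1$ and the fields through which $h_{w_l}$ and $\eta_{w_l}$ factor, for $l\leq k$. Let $w$ precede $w'$ in this sequence. The elements $g$ attached to primes after $w$ act trivially on the fields attached to $w$. So $h_w$ and $\eta_w$ take the same values on $\sigma_{w'}$ as on $\sigma_wg_w$. This gives
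\[
\alpha'(h_w(\sigma_{w'}))=(1+z)^{-1}\ell_w .
\]
Next, $h_{w'}-h_w$ is a cocycle that is locally trivial on $\Sigma$. Reciprocity for its cup product with $\eta_w$ gives, by \eqref{tame},
\[
\alpha'(h_{w'}(\sigma_w))=\ell_w+\langle X,\eta_w(\sigma_{w'})-\eta_w(\sigma_w)\rangle=(1+z)\ell_w .
\]
Since $R$ is finite, we can choose $w$ and $w'$ with $\ell_w=\ell_{w'}$. Then $h=(1+z)h_w-h_{w'}$ has all the required properties.
\end{proof}

\begin{prop}\label{newton}
Suppose there is a system of level $i$ whose local conditions all have depth at most $i+1-M$. Then, after adding finitely many good primes to $\Sigma$, there is a lift $\rho\colon\Gamma_\Sigma\to G(\cO)$ with $\rho\equiv\rho_i\bmod N_{i+1-M}$ and $\rho|_{\Gamma_v}\in\cX_v$ for all $v\in\Sigma$.
\end{prop}

\begin{proof}
For each $V$ let $\cS$ and $\cS^*$ be the Selmer and dual Selmer groups defined by the $\cT_v$. We first arrange that $\vpi^{M-1}\cS^*=0$. Put $M'=M/2+2C$.

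Suppose that $\phi\in\cS$ and $\psi\in\cS^*$ are not killed by $\vpi^{M'}$. By Lemma \ref{cheb} there is a good $w$ such that $\alpha'(\phi(\sigma_w))$ and $\langle X,\psi(\sigma_w)\rangle$ both generate ideals of length greater than $M/2$. Add $w$ to $\Sigma$, with the condition of Lemma \ref{good}. Map the new Selmer group to $RX$ by evaluation at $\tau_w$. The kernel is a submodule of $\cS$ of colength greater than $M/2$. The image has length less than $M/2$, by reciprocity with $\psi$. So the Selmer group has become smaller, and those of the other summands are unchanged. After finitely many steps $\vpi^{M'}$ kills $\cS$ or $\cS^*$. In the second case there is nothing more to do.

Suppose that $\vpi^{M'}\cS=0$. For $l\leq M$ put $V_l=V/\vpi^l$. Let $Z_l\subset Z^1(\Gamma_\Sigma,V_l)$ consist of the cocycles whose restrictions lie in the $\cT_v(V)/\vpi^l$. Let $\cS_l^*$ be the corresponding dual Selmer group. By the Greenberg--Wiles formula and Lemmas \ref{local} and \ref{good},
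\begin{equation}\label{gw}
|\cS_l^*|=|H^0(\Gamma,V_l^*)|\cdot|Z_l|/|V_l| .
\end{equation}
Since the $\cT_v$ are free, $Z_{M'}\cong Z_M[\vpi^{M'}]$. The module $\vpi^{M'}Z_M$ consists of coboundaries and is killed by $\vpi^{M-M'}$, so its order is at most $|V_{M-M'}|$. Thus $|Z_M|/|V_M|\leq|Z_{M'}|/|V_{M'}|$. By \eqref{gw} and Lemma \ref{bounds}(1), the length of $\cS^*$ exceeds that of $\cS^*_{M'}$ by at most $C$. The natural map $\cS^*_{M'}\to\cS^*$ has kernel of length at most $C$, and its image is killed by $\vpi^{M'}$. Hence $\cS^*$ is killed by $\vpi^{M'+2C}=\vpi^{M-1}$.

Now $\vpi^{M-1}o$ kills all the dual Selmer groups. So \eqref{back} has a solution on $\Gamma_\Sigma$ with $h-\vpi^{M-1}a_v\in\cT_v$ for every $v\in\Sigma$. By the assumption on depths, $\rho_{i+1}$ is part of a system with the same $\Sigma$ and the same local conditions. Its Selmer groups are unchanged, so we can repeat this step indefinitely. Since $\rho_{i+1}\equiv\rho_i\bmod N_{i+1-M}$, the lifts converge. The limit satisfies the local conditions, by compactness.
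\end{proof}

\subsection{Proof of Theorem \ref{C}}
Clearly (3) implies (2). Assume (2), and let $b$ be unramified. It is inflated from some $\Pi/N_t$. Take $S$ to contain the places where $b$ does not vanish on all local lifts. Then (1) is the reciprocity law for $\rho^*b$.

Assume (1). Put $P=N/N_{i_0}$, and choose $L\supset L_0(\mu_{p^{i_0+1}})$ splitting $\Pi/N_{i_0}$. Let $B=B_L((\Pi/N_{i_0})/\Gamma)$. Changing one local lift changes the pairing by a character of $B$. Consider the characters that arise in this way at infinitely many places. A class killed by all of them becomes unramified on $\Pi$, so by (1) it pairs to zero with $(\rho_v)$. Hence, after changing $\rho_v$ at finitely many places outside $S$, we may assume that $(\rho_v\bmod N_{i_0})$ is unobstructed over $L$. If the sum in (1) vanishes for all $b$, no change is needed. Enlarge $S$ to contain the places where $L$ or $\rho_v$ is ramified.

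Let $\cC\subset P$ be the image of the set of $G(\cO)$-conjugates of the root elements $u_\beta(x)$, with $x\in\vpi^n\cO$. As $\tilde G$ is simply connected, $\fg$ is spanned by root vectors and coroots. The identity
\[
\mathrm{Ad}(u_{-\beta}(1))X_\beta=X_\beta-H_\beta-X_{-\beta}
\]
shows that each $N_i/N_{i+1}$ is generated by conjugates of root elements of $N_i$. So Theorem \ref{finite} gives a lift of level $i_0$. It is full, by Definition \ref{sol}(3).

At a new ramified prime $w$ this lift is $(1,gu_\beta(x)g^{-1})$. It is the reduction of the local lift
\begin{equation}\label{stein}
\sigma_w\mapsto g\beta^\vee(\sqrt{q_w})g^{-1},\qquad\tau_w\mapsto gu_\beta(x)g^{-1},
\end{equation}
where $\sqrt{q_w}\equiv1\bmod p^{i_0}$. Add these primes to $S$, with these lifts. Lemma \ref{local} now gives a system of level $i_0$.

Apply Proposition \ref{double} until $i+1-M$ exceeds the depths at $S$. All other depths equal $D+M$. Proposition \ref{newton} then gives $\rho$. The inertia groups at the primes in \eqref{stein} map into $N$ and generate it modulo its Frattini subgroup, so $\rho(\Gamma)\supset N$. The remaining assertions hold by the choice of local conditions. \qed

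\section{The obstruction for large $p$}\label{s:large}

Let $p$ be as in Theorem \ref{E}. Then $[\fg,\fg]=\fg$, so the closure of $[N,N_i]$ is $N_{i+1}$. For each simple factor of $\fg_k$ fix a nondegenerate invariant form $K_a$. Call $(X,Y)$ a \emph{special pair} if, up to conjugation by $\tilde G(k)$, we have $X\in kX_\gamma$ for a root $\gamma$ and one of the following holds:
\begin{itemize}
\item $Y\in kX_\beta$, where $\beta+\gamma$ is neither a root nor zero;
\item $Y\in\mathrm{Lie}(T)$ and $\gamma(Y)=0$.
\end{itemize}

\begin{lemma}\label{lie}
A biadditive map $\fg_k\times\fg_k\to\mu_p$ that vanishes on special pairs can be written uniquely as $l([X,Y])+\sum_al_a(K_a(X,Y))$, with $l$ and the $l_a$ additive.
\end{lemma}

\begin{proof}
Different simple factors pair trivially, so assume that $\fg_k$ is simple, with highest root $\gamma_0$. We have $\fg_k\otimes_{\Fp}\fg_k=\bigoplus_{\iota\in\mathrm{Aut}(k)}\fg_k\otimes_k\fg_k^\iota$, and the span of the special pairs respects this decomposition. For $\iota\neq1$ the summand is irreducible under $\tilde G(k)$, by Steinberg's tensor product theorem. It contains $X_{\gamma_0}\otimes X_{\gamma_0}$, so it is spanned by special pairs.

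Let $\mathcal V$ be the quotient of $\fg_k\otimes_k\fg_k$ by the special pairs. The bracket and $K_a$ map it onto $\fg_k\oplus k$. We must show that this map is injective. For $\mathfrak{sl}_2$ with $|k|>3$, the tensors $X\otimes X$ with $X$ nilpotent span five dimensions, and this suffices.

For $p\gg0$, $\mathcal V$ is a semisimple $\tilde G$-module. A constituent of highest weight $\nu$ corresponds to a linear form $f$ that is supported in weight $\nu$ and kills $\mathfrak n^-\mathcal V$. Since $X_{\gamma_0}\otimes\fg_k$ generates $\mathcal V$ under $\mathfrak n^-$, the form $f$ is determined by its values on $X_{\gamma_0}\otimes\fg_{\nu-\gamma_0}$. So $\nu$ is a root or zero, and it occurs at most once.

Suppose that $\nu\neq\gamma_0$ is a root. Then $\beta=\nu-\gamma_0$ is a negative root not proportional to $\nu$. Choose $H\in\ker\nu$ with $\beta(H)\neq0$. Apply $f$ to $X_\beta\cdot(X_{\gamma_0}\otimes H)$. As $(X_\nu,H)$ is special, we get $f(X_{\gamma_0}\otimes X_\beta)=0$, so $f=0$. Only $\nu=\gamma_0$ and $\nu=0$ remain.
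\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let $b$ be unramified. We show that $b|_N=0$. Suppose that $u\in N$ is conjugate to a root element or has finite order, and that $z\in N$ commutes with $u$. At primes split in a large field there are local lifts arbitrarily close to $(z,u)$. For a root element, multiply the Frobenius in \eqref{stein} by $z$. In the finite order case, use $(z,u)$ itself. By \eqref{comm}, lifts of $z$ and $u$ commute in the central extension defined by $b|_N$.

Suppose that $b|_N\neq0$, and let $i\geq1$ be minimal such that it is inflated from $N/N_{i+1}$. A preimage in $H^2(N/N_{i+1},\mu)$ has a commutator pairing
\[
N/N_2\times N_i/N_{i+1}\to\mu_p .
\]
Special pairs lift to commuting pairs $(u,z)$ as above, so Lemma \ref{lie} applies to this pairing. The preimage is unique up to the transgression of a character $l$ of $N_{i+1}/N_{i+2}$, and this transgression has pairing $\pm l([X,Y])$. So there is a unique preimage whose pairing is $\sum l_a(K_a(X,Y))$. By uniqueness, this pairing is $\Gamma$-equivariant.

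It vanishes in all three cases. In case (c) this is clear. In case (a), $\Gamma_{\tilde F}$ preserves each $K_a$ but acts nontrivially on $\mu_p$. In case (b), take $u=\gamma^\vee(\zeta)$ and $z=\gamma^\vee(1+\vpi^ix)$, and use $K_a(H_\gamma,H_\gamma)\neq0$. Hence the part of the extension over $N_i/N_{i+1}$ is central. It splits, because $\mu$ is divisible. So $b|_N$ is inflated from $N/N_i$, a contradiction.

Thus, modulo $H^2(\Gamma,\mu)$, the class $b$ lies in $H^1(\Gamma,\Hom(N/N_2,\mu))$. It is therefore inflated from $\Pi/N_2$, and the first assertion follows from reciprocity. If $\cO'/\cO$ is ramified, with uniformizer $\vpi'$, then $\cO\to\cO'/\vpi'^2$ factors through $k$. So $\br$ itself gives the required lift modulo $\vpi'^2$. Conditions (a) and (c) persist over $\cO'$.
\end{proof}

\begin{cor}\label{fkp}
The conclusion of Theorem \ref{A} holds with its two bulleted hypotheses replaced by either (a) or (c) of Theorem \ref{E}. For $\GL_2$ it holds for all $p\geq3$.
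\end{cor}

\begin{proof}
By \cite[Lemma 4.9]{FKP1}, there is a fixed finite extension of $E$ over which the given local lifts are limits of smooth points of the prescribed components. Enlarge $k$ if necessary and pass to a further ramified extension. Then apply Theorems \ref{E} and \ref{C} to such smooth points. A lift close enough to a smooth point lies on the same component.
\end{proof}

The next example shows that the obstruction need not be visible modulo $\vpi^{2n}$.

\begin{eg}\label{meta}
Let $p\geq5$, $E=\Q_p(\zeta_p)$, $G=\SL_2$ and $n=2$. Let $F$ be a function field containing $\mu_p$. Let $\chi\colon\Gamma\to\mu_p(E)$ be ramified at a place $v_0$. Put $\rho_0=\diag(\chi,\chi^{-1})$ and $\br=\rho_0\bmod\vpi^2$. Let $\rho_v=\rho_0|_{\Gamma_v}$, except that at $v_0$ we multiply the image of Frobenius by $\diag(1+p,(1+p)^{-1})$. These local lifts agree with $\rho_0$ modulo $\vpi^{p-1}$.

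Kubota's $p$-fold cover of $\SL_2(E)$ \cite{Ku} gives a class $b\in H^2(\Pi,\mu_p)$. The cover splits uniquely over each unipotent subgroup. The commutator of lifts of $\diag(x,x^{-1})$ and $\diag(y,y^{-1})$ is the Hilbert symbol $(x,y)^{\pm2}$.

Where $\chi$ is unramified, any local lift sends $\tau_v$ to an element $u\in N_2$ that is conjugate to $u^{q_v}$. Its eigenvalues are roots of unity congruent to $1$ modulo $\vpi^2$, so $u$ is unipotent. The canonical lift of $u$ satisfies the tame relation. Hence $b$ is unramified.

The pairing of $b$ with $\rho_0$ is zero. The change at $v_0$ alters it by $(1+p,\chi(\tau_{v_0}))^{\pm2}$. This is nontrivial, because the norm $(1+p)^{p-1}$ is not $1$ modulo $p^2$. So $(\rho_v)$ cannot be approximated by global lifts of $\br$ over $\cO$.
\end{eg}

\section{Automorphy}\label{s:aut}

\begin{proof}[Proof of Theorem \ref{B}]
(1) Corollary \ref{D} gives a finitely ramified $\rho$, congruent to $\rho_0$, whose image contains an open subgroup of $\SL_d(\cO)$. So $\rho$ is absolutely irreducible. After a twist by a character of the constant field, its determinant has finite order. By \cite{Laf}, $\rho$ is attached to a cuspidal automorphic representation. By \cite[Theorem 1.1]{Luo}, every $\br\colon\Gamma_F\to\GL_d(k)$ has a finitely ramified lift $\rho_0$ over some $\cO$. Apply the first assertion to it.

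(2) We follow the proof of \cite[Theorem 7.4]{FKP2}. After a twist, $\br$ is an extension of $1$ by a character. By \cite[Lemma 7.2]{FKP2} there are local lifts with a common global determinant, the one at $p$ being ordinary and potentially crystalline. The global hypotheses on $\br$ enter that proof only through the appeal to Theorem \ref{A}. Since $\mu_p\not\subset\Q$, we can use Corollary \ref{fkp} in its place, with an ordinary component at $p$. The resulting irreducible lift is modular by \cite{SW} and \cite{Pan}.
\end{proof}

\end{document}
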